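\documentclass{amsart}

\usepackage{amssymb,latexsym}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{The non-cancellation problem for finite complexes and odd spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Charlap, and Hilton and Roitberg, found manifolds of different homotopy types which become equivalent after multiplication with an odd-dimensional sphere. We prove that odd spheres account for every failure of cancellation among finite complexes: if $X\times Z\simeq Y\times Z$, then $X\times S\simeq Y\times S$ for an explicit product $S$ of spheres of distinct odd dimensions. We also show that $X^m\simeq Y^m$ for some $m$, and we bound the number of possible $Y$. Results of this kind were known for finite H-spaces. We need neither a multiplication nor any condition on fundamental groups. The proof reduces the problem to linear algebra on the Hurewicz images of the Gottlieb groups.
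\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be finite complexes, by which we always mean connected finite CW-complexes. We call $X$ and $Y$ \emph{product equivalent} if there is a finite complex $Z$ with
\begin{eqnarray*}
X\times Z&\simeq&Y\times Z.
\end{eqnarray*}
The non-cancellation problem is to describe how far this relation is from homotopy equivalence. For a finite set $T$ of positive odd integers we write
\begin{eqnarray*}
S_T&=&\prod_{n\in T}S^n,
\end{eqnarray*}
the empty product being a point.

The two relations are different. Charlap \cite{charla} constructed flat manifolds $X\not\simeq Y$ with $X\times S^1\cong Y\times S^1$, and Hilton and Roitberg \cite{hilroi} found a simply connected manifold $E\not\simeq Sp(2)$ with $E\times S^3\cong Sp(2)\times S^3$. Further examples are given in \cite{himiro}. As the extra factor in the classical examples is an odd sphere, one is led to the following question.

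\begin{question}\label{question}
Let $X$ and $Y$ be product equivalent. Is there a product $S$ of odd-dimensional spheres with $X\times S\simeq Y\times S$?
\end{question}

For finite H-spaces the situation has been understood since the work of Mislin \cite{mislin}, Zabrodsky \cite{zabrod} and Wilkerson \cite{wilker}. They relate cancellation to the genus, and show that finite H-spaces of the same genus become equivalent after multiplication with odd spheres, and also after taking a power. See \cite{huanwu} for more recent work on $p$-local H-spaces. Rationally there is unique factorization, see \cite{boddou} and \cite{ration}, so the phenomenon is an integral one. In group theory, Hirshon \cite{hirsh1,hirsh2} proved the analogous statements, with $\Z$ in place of the spheres, when the common factor satisfies the maximal condition for normal subgroups. For general finite complexes Question \ref{question} has, to our knowledge, remained open, even in the simply connected case.

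We answer it positively and identify the spheres. Let $G_n(X)\subset\pi_n(X)$ be the Gottlieb group (see Section \ref{seccyclic}), and let $L_n(X)\subset H_n(X;\Z)$ be its image under the Hurewicz homomorphism. The \emph{type} of $X$ is
\begin{eqnarray*}
T(X)&=&\{n\geq 1\,|\,L_n(X)\mbox{ is infinite}\}.
\end{eqnarray*}
This is a finite set of odd integers by Lemma \ref{typeodd}.

\begin{theorem}\label{main}
Let $X,Y,Z$ be finite complexes with $X\times Z\simeq Y\times Z$, and let $T=T(X)\cap T(Z)$. Then $X\times S_T\simeq Y\times S_T$.
\end{theorem}

Hence a single test space, depending only on $X$, decides product equivalence.

\begin{corollary}
Finite complexes $X$ and $Y$ are product equivalent if and only if $X\times S_{T(X)}\simeq Y\times S_{T(X)}$. If $X$ is aspherical, this holds if and only if $X\times S^1\simeq Y\times S^1$.
\end{corollary}

The results on powers and on the number of homotopy types also extend to all finite complexes. In Definition \ref{admissible} we introduce the notion of an integer \emph{admissible} for $X$. Such integers exist for every $X$.

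\begin{theorem}\label{powers}
Let $X$ be a finite complex, let $M$ be admissible for $X$, and let $m$ be the order of $(\Z/M)^\times/\{\pm1\}$.
\begin{enumerate}
\item Every $Y$ which is product equivalent to $X$ satisfies $Y^m\simeq X^m$.
\item There are at most $m^{|T(X)|}$ homotopy types of such $Y$.
\end{enumerate}
\end{theorem}

For an H-space one can add maps, and so treat an equivalence between products like an invertible matrix. In general it is only possible to add \emph{cyclic} maps to a given map. Our strategy is first to remove the factor $Z$ modulo cyclic maps, and then to show that the remaining error is controlled by the finitely generated groups $L_n$. What is left in the end is one determinant in each degree of $T(X)\cap T(Z)$, and a sphere of that dimension absorbs it. The use of such determinants goes back to Zabrodsky \cite{zabrod}.

Section \ref{seccyclic} sets up the calculus of cyclic maps. In Section \ref{secbundles} we show that no sphere can be left out of Theorem \ref{main}, even for closed manifolds. Section \ref{secinv} studies the groups $L_n$ and gives a criterion for a map to be a homotopy equivalence. The common factor is removed in Section \ref{secremove}, and the two theorems are proven in Section \ref{secmod}.

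\section{Cyclic maps and normal maps}\label{seccyclic}

The letters $A,U,V$ denote finite complexes. They have a base vertex, and maps and homotopies are based. We use the same symbol for a map and for the homomorphisms it induces. All homotopy groups are written additively, including $\pi_1$, and sums of homomorphisms are formed pointwise in the order written.

\begin{definition}[Gottlieb \cite{gottli}, Varadarajan \cite{varada}]
A map $\gamma:A\to U$ is \emph{cyclic} if there is a map $\mu:A\times U\to U$ with $\mu(a,\ast)=\gamma(a)$ and $\mu(\ast,u)=u$. The classes of cyclic maps $S^n\to U$ form the \emph{Gottlieb group} $G_n(U)$.
\end{definition}

By homotopy extension it suffices that the two equations hold up to homotopy. Given such $\gamma$ and $\mu$, and any map $f:A\to U$, we define
\begin{eqnarray*}
(f+\gamma)(a)&=&\mu(a,f(a)).
\end{eqnarray*}
The choice of $\mu$ will not matter for our purposes.

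\begin{lemma}\label{cyclic}
Let $\gamma:A\to U$ be cyclic.
\begin{enumerate}
\item The composite $\gamma g$ is cyclic for every map $g$ into $A$. Thus $\gamma$ sends $\pi_n(A)$ to $G_n(U)$. The group $G_1(U)$ is central in $\pi_1(U)$.
\item On homotopy groups, $f+\gamma$ induces the sum of $f$ and $\gamma$. If $f$ is cyclic, so is $f+\gamma$.
\item There is a cyclic map $-\gamma$ inducing the negative of $\gamma$ on homotopy groups.
\item If $\gamma':A\to V$ is cyclic, so is $(\gamma,\gamma'):A\to U\times V$.
\item For odd $n$, a self-map of $S^n$ of degree $2$ is cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1), (4) and the first part of (2) follow from the definition and from $\pi_n(A\times U)=\pi_n(A)\times\pi_n(U)$. If $f$ is cyclic by means of $\nu$, then $f+\gamma$ is cyclic by means of $(a,u)\mapsto\mu(a,\nu(a,u))$. For (3), regard $\mu$ as a based map from $A$ to the path component $\mathcal{G}$ of the identity in the monoid of unbased self-maps of $U$. Since $\mathcal{G}$ is a path-connected monoid, $[A,\mathcal{G}]$ is a group, and we take the inverse of $\mu$. Finally, (5) is clear for $n=1$, and for larger odd $n$ it is the vanishing of the Whitehead product $[2\iota_n,\iota_n]$.
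\end{proof}

\begin{definition}
A map $f:U\to V$ is \emph{normal} if $f\gamma$ is cyclic for every cyclic map $\gamma$ into $U$. For normal maps $f,g:U\to V$ we write $f\sim g$ if there is a cyclic map $\gamma$ such that $f$ and $g+\gamma$ agree on all homotopy groups. The constant map is denoted by $0$.
\end{definition}

\begin{lemma}\label{normal}
Cyclic maps, homotopy equivalences, projections $U\times V\to U$ and inclusions $U\to U\times V$ are normal. If $f$ and $g$ are normal and $\gamma$ is cyclic, then $fg$, $(f,g)$ and $f+\gamma$ are normal whenever they are defined. The relation $\sim$ is an equivalence relation on normal maps, compatible with composition and Cartesian products.
\end{lemma}

\begin{proof}
If $f$ has a right homotopy inverse $s$, and $\gamma$ is cyclic by means of $\mu$, then $f\gamma$ is cyclic by means of $f\mu(\id\times s)$. This covers equivalences and projections. Cyclic maps, inclusions, composites and pairs are covered by the definition and Lemma \ref{cyclic} (1) and (4). For sums, use $(f+\gamma)\gamma'=f\gamma'+\gamma\gamma'$. The relation $\sim$ is an equivalence relation compatible with products by Lemma \ref{cyclic}. Compatibility with composition follows from the identity
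\begin{eqnarray*}
(f+\gamma)(g+\gamma')&=&fg+f\gamma'+\gamma(g+\gamma')
\end{eqnarray*}
on homotopy groups, in which the last two terms are cyclic.
\end{proof}

In particular, normal maps preserve Gottlieb groups, and $G_n(U\times V)=G_n(U)\times G_n(V)$.

The \emph{components} of a map $h:\prod U_i\to\prod V_j$ are the maps $U_i\to V_j$ obtained by composing $h$ with an inclusion and a projection. The components of a homotopy equivalence are normal. The next lemma is a homotopy version of the centrality statement in the Remak-Krull-Schmidt theorem for groups.

\begin{lemma}\label{cross}
Let $h:\prod U_i\to\prod V_j$ be a homotopy equivalence between finite products, with homotopy inverse $h'$. If $i\neq l$, then the composite $U_i\to V_j\to U_l$ of a component of $h$ and a component of $h'$ is cyclic.
\end{lemma}

\begin{proof}
After grouping factors and using Lemma \ref{cyclic} (1), we may assume that $h=(h_1,h_2):U_1\times U_2\to V_1\times V_2$, $h'=(h_1',h_2')$, $i=j=1$ and $l=2$. Put
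\begin{eqnarray*}
\mu(u_1,u_2)&=&h_2'\big(h_1(u_1,u_2),\,h_2(\ast,u_2)\big).
\end{eqnarray*}
For $u_2=\ast$ this is the composite in question. For $u_1=\ast$ it is $h_2'h(\ast,u_2)$, which is homotopic to the identity.
\end{proof}

\section{Sphere bundles over products of spheres}\label{secbundles}

The examples of this section are not used in the proofs of the two theorems. They rely on the following classical facts, for $p$ an odd prime. The stable stems $\pi_n^s$ with $0<n<2p-3$ are finite of order prime to $p$. There is a stable vector bundle over $S^{2p-2}$ whose spherical fibration has order $p$ and whose Wu class $q_1\in H^{2p-2}(S^{2p-2};\F_p)$ is nonzero, see \cite{adams}. Here $q_1$ is the additive characteristic class defined by the action of $\mathcal{P}^1$ on the Thom class. Also, $q_1$ of the tangent bundle is a homotopy invariant of closed orientable manifolds \cite{atiyah}.

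\begin{proposition}\label{sharp}
Let $T$ be a nonempty finite set of positive odd integers. There are closed smooth manifolds $X$ and $Y$ with $X\times S_T\simeq Y\times S_T$, such that $X\times S'\not\simeq Y\times S'$ whenever $S'$ is a product of spheres whose dimensions lie in a proper subset of $T$.
\end{proposition}

\begin{proof}
Choose distinct primes $p_n\geq5$ for $n\in T$ so that the odd numbers $a_n=2p_n-2-n$ are distinct and larger than $\max T$. Let $\xi_n$ be a stable bundle over $S^n\wedge S^{a_n}=S^{2p_n-2}$ as above. Put $B=\prod_{n\in T}S^n\times S^{a_n}$, and let $\xi$ be the sum of the pullbacks of the $\xi_n$ to $B$. Represent $\xi$ and $2\xi$ by bundles of rank $b+1$, where $b>\dim (B\times S_T)+1$, and let $X$ and $Y$ be their sphere bundles.

Fix $n\in T$ and write $p=p_n$, $a=a_n$. By Lemma \ref{cyclic} (5), the matrix $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and its transpose are induced on $H_n$ by self-equivalences of $S^n\times S^n$. Modulo $p$ they generate $SL_2(\F_p)$. So there is a self-equivalence $e_n$ whose first coordinate $f:S^n\times S^n\to S^n$ has bidegree congruent to $(2,0)$ modulo $p$.

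Let $x:S^{n+a}\to BG$ classify the stable spherical fibration of $\xi_n$. On
\begin{eqnarray*}
(S^n\times S^n)\wedge S^a&\simeq&S^{n+a}\vee S^{n+a}\vee S^{2n+a}
\end{eqnarray*}
the map $x\circ(f\wedge\id)$ is $(2x,0,x\circ\kappa)$ with $\kappa\in\pi_n^s$. As $BG$ is an H-space, $x\circ\kappa$ is killed both by $p$ and by the order of $\kappa$, so it is zero. We get the same map if $f$ is replaced by the first projection followed by a map of degree $2$. Hence the $e_n$ combine to a self-equivalence $e$ of $B\times S_T$ such that $e^\ast\xi$ and $2\xi$ are stably fibre homotopy equivalent. By the choice of $b$ we get $X\times S_T\simeq Y\times S_T$.

Now assume that $S^n$ does not occur in $S'$. In degrees below $b$, the cohomology rings of $X\times S'$ and $Y\times S'$ agree with the exterior algebra $H^\ast(B\times S';\Z)$. This has exactly one generator $v$ of degree $n$ and exactly one generator $w$ of degree $a$. A homotopy equivalence therefore sends $vw$ to $\pm vw$, modulo products of three or more generators. The stable tangent bundles are the pullbacks of $\xi$ and $2\xi$, so their Wu classes at $p$ are $\lambda vw$ and $2\lambda vw$ with $0\neq\lambda\in\F_p$. Since $2\not\equiv\pm1$ modulo $p$, there is no homotopy equivalence.
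\end{proof}

\section{Basic homology invariants of normal maps}\label{secinv}

For $n\geq1$ let $P_n(U)\subset H_n(U;\Z)$ be the image of the Hurewicz homomorphism, and put
\[
P(U)=\bigoplus_{n\geq1}P_n(U),\qquad L(U)=\bigoplus_{n\geq1}L_n(U).
\]
Then $L(U)\subset P(U)$ are finitely generated graded abelian groups. Both are functorial for normal maps and turn products into direct sums. A cyclic map $U\to V$ sends $P(U)$ to $L(V)$. As $P$ and $L$ are quotients of the homotopy groups and the Gottlieb groups, an additive relation between normal maps which holds on homotopy groups also holds on $P$ and $L$.

\begin{lemma}[Gottlieb \cite{gottli}]\label{typeodd}
If $n$ is even, then $L_n(U)$ is finite.
\end{lemma}

\begin{proof}
Suppose that $\mu:S^n\times U\to U$ belongs to a cyclic map whose Hurewicz image has infinite order. The formula $\mu^\ast x=1\times x+\iota\times\theta(x)$, with $\iota$ a generator of $H^n(S^n;\Z)$, defines a derivation $\theta$ of $H^\ast(U;\Q)$, and $\theta(u)=1$ for some $u$ of degree $n$. From $\theta(u^k)=ku^{k-1}$ we see that no power of $u$ vanishes. This is impossible in a finite complex.
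\end{proof}

\begin{definition}\label{admissible}
A positive even integer $M$ is \emph{admissible for $U$} if it kills the torsion subgroup of $L(U)$, and if for every odd $n$ and every homomorphism $\lambda:L_n(U)\to\Z=H_n(S^n;\Z)$, the multiple $M\lambda$ is induced by a cyclic map $U\to S^n$.
\end{definition}

\begin{lemma}\label{realize}
Admissible integers have the following properties.
\begin{enumerate}
\item Every $U$ has an admissible integer, and its positive multiples are again admissible. If $M$ is admissible for $U$ and $V$, it is admissible for $U\times V$.
\item If $M$ is admissible for $U$ and $V$, then every graded homomorphism $L(U)\to L(V)$ with image in $ML(V)$ is induced by a cyclic map.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Serre \cite[Ch.V]{serre}, for odd $n$ every class in $H^n(U;\Z)$ has a nonzero multiple which is the pullback of the generator under a map $U\to S^n$. A nonzero multiple of any $\lambda$ extends to $H_n(U;\Z)$, so a further nonzero multiple is induced by a map to $S^n$. This map becomes cyclic if we follow it by a map of degree $2$. By Lemma \ref{cyclic}, the homomorphisms induced by cyclic maps thus form a subgroup of finite index in $\mathrm{Hom}(L_n(U),\Z)$. This gives the first sentence of (1). For the second, compose cyclic maps $U\to S^n$ and $V\to S^n$ with the projections and add them.

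For (2) it is enough to treat one degree $n$, as cyclic maps can be added. The group $ML_n(V)$ is free, with a basis $My_1,\ldots,My_r$, and it is zero if $n$ is even. Our homomorphism therefore has the form $x\mapsto\sum_iM\lambda_i(x)y_i$. Let $g_i:U\to S^n$ induce $M\lambda_i$, and let $\alpha_i:S^n\to V$ be a cyclic map representing $y_i$. The sum of the cyclic maps $\alpha_ig_i$ induces the given homomorphism in degree $n$ and zero in all other degrees.
\end{proof}

We next describe a class of maps for which $L$ detects homotopy equivalences.

\begin{definition}\label{near}
A normal map $F:U\to U$ is \emph{near the identity} if there is a normal map $\eta:U\to U$ such that
\begin{enumerate}
\item $F+\eta=1$ on all homotopy groups,
\item $\eta F\sim0$,
\item $\eta$ sends $\pi_1(U)$ to $G_1(U)$ and $P(U)$ to $L(U)$.
\end{enumerate}
\end{definition}

This property depends only on the class of $F$ under $\sim$, since we can use $\eta-\gamma$ for $F+\gamma$. In particular it holds if $F\sim\id$.

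\begin{proposition}\label{criterion}
If $F:U\to U$ is near the identity and bijective on $L(U)$, then $F$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
By (1) and (3), $F$ is the identity on $P(U)/L(U)$, so it is an automorphism of $P(U)$. The inverse automorphism satisfies a monic integer polynomial, because $P(U)$ is finitely generated. Hence there is $Q\in\Z[t]$ with $FQ(F)=1$ on $P(U)$.

By (2) we have $\eta F^i\sim0$ for all $i\geq1$. So by adding cyclic maps to $\eta$ we obtain a normal map $E:U\to U$ with
\begin{eqnarray*}
E&=&\eta-\eta FQ(F)
\end{eqnarray*}
on homotopy groups, where $\eta FQ(F)$ stands for the corresponding integer combination of the $\eta F^i$. The map $E$ is zero on $P(U)$, and it sends $\pi_1(U)$ into the abelian group $G_1(U)$.

Let $W$ be the mapping telescope of $E$. Its homotopy and homology groups are the direct limits of those of $U$ along $E$. Thus $\pi_1(W)$ is abelian, and all Hurewicz homomorphisms of $W$ are zero. The Hurewicz theorem gives $\pi_n(W)=0$ for all $n$ by induction. So every element of $\pi_n(U)$ is killed by a power of $E$.

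Let $C$ be one of the abelian groups $G_1(U)$ or $\pi_n(U)$ with $n\geq2$. By what we have just shown, $1-E$ is an automorphism of $C$. Since $\eta=1-F$ on $C$, we have
\begin{eqnarray*}
1-E&=&F\,\big(1+(1-F)Q(F)\big).
\end{eqnarray*}
The two factors commute, so $F$ is an automorphism of $C$. As $F$ is the identity on $\pi_1(U)/G_1(U)$, it is bijective on all homotopy groups, and Whitehead's theorem applies.
\end{proof}

\section{Removing a common factor modulo cyclic maps}\label{secremove}

Fix a homotopy equivalence $h:X\times Z\to Y\times Z$ and a homotopy inverse $h'$. We denote their components by
\begin{gather*}
a:X\to Y,\quad b:Z\to Y,\quad c:X\to Z,\quad d:Z\to Z,\\
a':Y\to X,\quad b':Z\to X,\quad c':Y\to Z,\quad d':Z\to Z.
\end{gather*}
To cancel a finite set $Z$ from a bijection $X\sqcup Z\to Y\sqcup Z$, one follows each point of $X$ until it leaves $Z$. We imitate this familiar argument. Define normal maps
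\[
\phi_0=a,\qquad \psi_0=a',\qquad \phi_i=bd^{i-1}c,\qquad \psi_i=b'(d')^{i-1}c'\qquad(i\geq1),
\]
\[
u_i=d^ic:X\to Z,\qquad r_i=b'(d')^i:Z\to X,\qquad \eta_i=r_iu_i\qquad(i\geq0).
\]
On homotopy groups, $h'h\simeq\id$ gives $1=a'a+b'c$ and $1=c'b+d'd$. The first equation says $1=\psi_0\phi_0+\eta_0$. Composing the second with $r_{i-1}$ and $u_{i-1}$ gives $\eta_{i-1}=\psi_i\phi_i+\eta_i$. So for every $k\geq0$ we have
\begin{eqnarray}\label{telescoping}
1&=&\psi_0\phi_0+\cdots+\psi_k\phi_k+\eta_k
\end{eqnarray}
on the homotopy groups of $X$.

Let $X_i$ and $Y_i$ be copies of $X$ and $Y$. Define a homotopy equivalence
\[
H_k:X_0\times\cdots\times X_k\times Z\longrightarrow Y_0\times\cdots\times Y_k\times Z
\]
by applying $h$ first to the coordinates in $X_k\times Z$, then to those in $X_{k-1}\times Z$, and so on down to $X_0\times Z$. Applying $h'$ in the opposite order gives a homotopy inverse $H_k'$. The components $X_i\to Y_0$ and $X_i\to Z$ of $H_k$ are $\phi_i$ and $u_i$. The components $Y_0\to X_i$ and $Z\to X_i$ of $H_k'$ are $\psi_i$ and $r_i$.

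\begin{lemma}\label{orthogonal}
The maps $\psi_l\phi_i$ and $r_lu_i$ are cyclic for $l\neq i$, and $\eta_k\psi_i$ is cyclic for $i\leq k$.
\end{lemma}

\begin{proof}
Take $k\geq i,l$. Lemma \ref{cross} for $H_k$ applies to the composites $X_i\to Y_0\to X_l$ and $X_i\to Z\to X_l$. Lemma \ref{cross} for $H_k'$ applies to $Y_0\to X_i\to Z$ and shows that $u_i\psi_i$ is cyclic. Finally $\eta_k\psi_i=r_kd^{k-i}(u_i\psi_i)$ for $i\leq k$, and $r_kd^{k-i}$ is normal.
\end{proof}

We now show that the remainder $\eta_k$ satisfies condition (3) of Definition \ref{near} for large $k$.

\begin{lemma}\label{stopP}
For all sufficiently large $k$, the map $\eta_k$ sends $P(X)$ to $L(X)$.
\end{lemma}

\begin{proof}
We use the functor $P/L$, on which cyclic maps vanish. As $P(Z)/L(Z)$ is finitely generated, for large $k$ the image of $u_k$ lies in the sum of the images of $u_0,\ldots,u_{k-1}$. These are killed by $r_k$ according to Lemma \ref{orthogonal}.
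\end{proof}

The fundamental group of $Z$ need not satisfy a chain condition, so for it we use the dimension of $Z$ instead. The tool is the cohomology class introduced by Berstein \cite{berste}.

\begin{lemma}\label{stoppi}
For $k\geq\dim Z$, the map $\eta_k$ sends $\pi_1(X)$ to $G_1(X)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\pi_1(X)/G_1(X)$, and let $\varepsilon_i:\pi_1(X)\to\Gamma$ be $\eta_i$ followed by the projection. For $i\leq k$, apply $\varepsilon_k$ to equation (\ref{telescoping}) with index $i$. By Lemma \ref{orthogonal} this gives $\varepsilon_k=\varepsilon_k\eta_i$. Since $\eta_k$ is normal, $\varepsilon_k$ kills $G_1(X)$, and so $\ker\varepsilon_i\subset\ker\varepsilon_k$.

Suppose that $\varepsilon_k$ is nontrivial. Let $p$ be a prime dividing the order of its image, or any prime if the image is infinite. Then for every $i\leq k$ the image $\Gamma_i$ of $\varepsilon_i$ is infinite or has order divisible by $p$. Let $J$ be the augmentation ideal of $\F_p\Gamma$, and let $\beta\in H^1(\Gamma;J)$ be the class of the cocycle $g\mapsto g-1$, formed in the group ring.

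The class $\varepsilon_i^\ast\beta\in H^1(X;\varepsilon_i^\ast J)$ is nonzero. Otherwise there is $v\in J$ with $g-1=(g-1)v$ for all $g\in\Gamma_i$, so that $1-v$ is a $\Gamma_i$-invariant element of $\F_p\Gamma$ of augmentation $1$. But the coefficients of an invariant element are constant on cosets of $\Gamma_i$, so its augmentation is $0$.

Now consider the composite
\[
X^{k+1}\longrightarrow Z\longrightarrow X^{k+1}\longrightarrow(B\Gamma)^{k+1},
\]
where the first map is the $Z$-coordinate of $H_k$ restricted to $X^{k+1}\times\{\ast\}$, and the second is $(r_0,\ldots,r_k)$. By Lemma \ref{orthogonal} it induces $\varepsilon_0\times\cdots\times\varepsilon_k$ on fundamental groups. It therefore pulls back $\beta\times\cdots\times\beta$ to $\varepsilon_0^\ast\beta\times\cdots\times\varepsilon_k^\ast\beta$. This class is nonzero by the K\"unneth theorem over $\F_p$, which applies to local coefficients since $X$ is finite. The class has degree $k+1$ and comes from $Z$, so $\dim Z\geq k+1$, a contradiction.
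\end{proof}

Define $\phi:X\to Y$ by letting $\phi(x)$ be the $Y_0$-coordinate of $H_k(x,\ldots,x,\ast)$. Define $\psi:Y\to X$ in the same way, with the roles of $h$ and $h'$ exchanged. Both maps are normal, and on homotopy groups
\[
\phi=\phi_0+\cdots+\phi_k,\qquad\psi=\psi_0+\cdots+\psi_k.
\]
Let $\gamma$ be the sum of the cyclic maps $\psi_l\phi_i$ with $l\neq i$ and $0\leq l,i\leq k$. Cyclic maps have central image on $\pi_1$, so (\ref{telescoping}) gives
\begin{eqnarray}\label{composite}
\psi\phi+\eta_k&=&1+\gamma
\end{eqnarray}
on all homotopy groups.

\begin{proposition}\label{nearinverse}
For all sufficiently large $k$, the maps $\psi\phi$ and $\phi\psi$ are near the identity.
\end{proposition}

\begin{proof}
For $\psi\phi$ take $\eta=\eta_k-\gamma$. Condition (1) of Definition \ref{near} is (\ref{composite}). Condition (2) holds because $\eta_k\psi\sim0$ by Lemma \ref{orthogonal}, and (3) follows from Lemmas \ref{stopP} and \ref{stoppi}. Exchanging $h$ and $h'$ gives the statement for $\phi\psi$.
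\end{proof}

\section{Equivalences modulo an admissible integer}\label{secmod}

\begin{definition}
Let $M$ be admissible for $U$ and $V$. An \emph{$M$-equivalence} from $U$ to $V$ is a pair of normal maps $\phi:U\to V$, $\psi:V\to U$ with $\psi\phi\sim\id$ and $\phi\psi\sim\id$, which induce mutually inverse isomorphisms between $L(U)/ML(U)$ and $L(V)/ML(V)$.
\end{definition}

Composites and Cartesian products of $M$-equivalences are $M$-equivalences. The torsion subgroup of $L$ injects into $L/ML$, so $\phi$ and $\psi$ restrict to mutually inverse isomorphisms of torsion subgroups. On the torsion-free quotients of $L_n(U)$ and $L_n(V)$ they are mutually inverse modulo $M$. Hence these quotients have the same rank, and $\phi$ has a determinant $\delta_n(\phi)$ on them. It is an integer prime to $M$, defined up to sign, and we set it equal to $1$ if the rank is zero.

\begin{lemma}\label{detone}
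Let $(\phi,\psi)$ be an $M$-equivalence from $U$ to $V$ with $\delta_n(\phi)\equiv\pm1$ modulo $M$ for all $n$. Then $U\simeq V$.
\end{lemma}

\begin{proof}
Split $L_n(U)$ and $L_n(V)$ into torsion and free parts. The reduction $SL_r(\Z)\to SL_r(\Z/M)$ is surjective, so the matrix of $\phi$ on the free parts is congruent modulo $M$ to an invertible integer matrix. Changing only this block, we get a graded isomorphism $\Phi:L(U)\to L(V)$ such that $\Phi-\phi$ has image in $ML(V)$. Then $\Phi^{-1}-\psi$ has image in $ML(U)$.

By Lemma \ref{realize} (2) there are maps $\phi'\sim\phi$ and $\psi'\sim\psi$ inducing $\Phi$ and $\Phi^{-1}$. We have $\psi'\phi'\sim\id$ and $\phi'\psi'\sim\id$, and both composites are the identity on $L$. By Proposition \ref{criterion} both are homotopy equivalences, and therefore so is $\phi'$.
\end{proof}

\begin{proposition}\label{existence}
Assume $X\times Z\simeq Y\times Z$, and let $M$ be admissible for $X$ and $Y$. Then there is an $M$-equivalence $(\phi,\psi)$ from $X$ to $Y$ with $\delta_n(\phi)=\pm1$ for all $n\notin T(Z)$.
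\end{proposition}

\begin{proof}
We keep the notation of Section \ref{secremove}, and use a bar for the functor $L/ML$. Let $R$ be the ring of those endomorphisms of $\bar X\oplus\bar Y\oplus\bar Z$ whose matrix entries are integer combinations of homomorphisms induced by normal maps. This is a finite ring, containing the projections $e_X,e_Y,e_Z$ onto the three summands. The components of $h$ and $h'$ give an isomorphism of right $R$-modules
\begin{eqnarray*}
e_XR\oplus e_ZR&\cong&e_YR\oplus e_ZR.
\end{eqnarray*}
The Krull-Schmidt theorem for finite modules implies $e_XR\cong e_YR$. So there are $\theta\in e_YRe_X$ and $\theta'\in e_XRe_Y$ with $\theta'\theta=e_X$ and $\theta\theta'=e_Y$.

Call a cyclic map \emph{small} if it vanishes on $L_n\otimes\Q$ for all $n\notin T(Z)$. The matrices whose entries are induced by small cyclic maps form a two-sided ideal $I$ of $R$, by Lemmas \ref{cyclic} and \ref{normal}. A cyclic map which factors through $Z$ by normal maps is small. This applies to $\psi_l\phi_i$ and $r_lu_i$ for $l\neq i$, and so the map $\gamma$ in (\ref{composite}) is small.

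The sequence $\bar r_i=\bar b'(\bar d')^i$ in $R$ is eventually periodic. So for every large $k$ there is $l>k$ with $\bar r_k=\bar r_l$, and then $\bar\eta_k=\bar r_l\bar u_k\in I$. By (\ref{composite}) and its counterpart for $h'$, we can thus choose $k$ so that Proposition \ref{nearinverse} holds and
\[
\bar\psi\bar\phi\equiv e_X,\qquad\bar\phi\bar\psi\equiv e_Y\pmod I.
\]
For $n\notin T(Z)$ both $\eta_k$ and $\gamma$ vanish on $L_n(X)\otimes\Q$, so $\psi\phi$ is the identity there.

The element $\theta'\bar\phi$ represents a unit of $e_XRe_X/e_XIe_X$. A surjection of finite rings is surjective on units, since modulo the radicals it is the projection onto a direct factor. So there is a unit $w$ of $e_XRe_X$ with $w\equiv\theta'\bar\phi$. Then $\theta w\equiv\bar\phi$, and its inverse satisfies $w^{-1}\theta'\equiv\bar\psi$. After adding small cyclic maps to $\phi$ and $\psi$, we may therefore assume that $\bar\phi$ and $\bar\psi$ are mutually inverse. The composites $\psi\phi$ and $\phi\psi$ are still near the identity, and $\psi\phi$ is still the identity on $L_n(X)\otimes\Q$ for $n\notin T(Z)$.

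By Lemma \ref{realize} (2) there is $F\sim\psi\phi$ which induces the identity on $L(X)$. It is a homotopy equivalence by Proposition \ref{criterion}. Put $\hat\psi=F^{-1}\psi$. Then $\hat\psi\phi\sim\id$, and $\hat\psi$ agrees with $\psi$ on $L(Y)$. The same argument for $\phi\psi$ gives a normal map $\check\psi$ with $\phi\check\psi\sim\id$, and $\hat\psi\sim\hat\psi\phi\check\psi\sim\check\psi$. Hence $(\phi,\hat\psi)$ is an $M$-equivalence. For $n\notin T(Z)$ we have $\delta_n(\hat\psi)\delta_n(\phi)=\pm1$, so $\delta_n(\phi)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $M$ admissible for $X$, $Y$ and all $S^n$ with $n\in T$, and let $(\phi,\psi)$ be as in Proposition \ref{existence}. For $n\notin T$ we have $\delta_n(\phi)=\pm1$, since $n\notin T(Z)$ or $L_n(X)$ has rank zero.

Let $n\in T$, and choose an integer $l_n$ with $l_n\delta_n(\phi)\equiv1$ modulo $M$. As $M$ is even, $l_n$ and $\delta_n(\phi)$ are odd. Since $n$ is odd, we can add cyclic maps of even degree to the identity of $S^n$ to get maps $s_n\sim\id$ and $t_n\sim\id$ of degrees $l_n$ and $\delta_n(\phi)$. The group $L(S^n)$ is infinite cyclic and concentrated in degree $n$, so $(s_n,t_n)$ is an $M$-equivalence with determinant $l_n$ in that degree.

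The product of $(\phi,\psi)$ with all the $(s_n,t_n)$ is an $M$-equivalence from $X\times S_T$ to $Y\times S_T$, and all its determinants are congruent to $\pm1$ modulo $M$. Lemma \ref{detone} gives $X\times S_T\simeq Y\times S_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{powers}]
Let $Y$ be product equivalent to $X$. We first show that $M$ is admissible for $Y$. Take a multiple $M'$ of $M$ which is admissible for $Y$, and an $M'$-equivalence $(\phi,\psi)$ from $X$ to $Y$ as in Proposition \ref{existence}. The torsion subgroups of $L(X)$ and $L(Y)$ are isomorphic, so $M$ kills both. For odd $n$ and $\lambda:L_n(Y)\to\Z$ write
\begin{eqnarray*}
M\lambda&=&M(\lambda-\lambda\phi\psi)+(M\lambda\phi)\psi.
\end{eqnarray*}
The homomorphism $\lambda-\lambda\phi\psi$ is divisible by $M'$, so it is induced by a cyclic map $Y\to S^n$. Also $M\lambda\phi$ is induced by a cyclic map $X\to S^n$. By Lemma \ref{cyclic}, $M\lambda$ is induced by a cyclic map.

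Thus $(\phi,\psi)$ is an $M$-equivalence. Its $m$-fold Cartesian power has determinants $\pm\delta_n(\phi)^m\equiv\pm1$ modulo $M$, and (1) follows from Lemma \ref{detone}.

For (2), choose such an $M$-equivalence for every $Y$, and assign to $Y$ the element
\begin{eqnarray*}
(\delta_n(\phi))_{n\in T(X)}&\in&\prod_{n\in T(X)}(\Z/M)^\times/\{\pm1\}.
\end{eqnarray*}
Suppose that $Y'$, with the $M$-equivalence $(\phi',\psi')$, receives the same element. Then $(\phi'\psi,\phi\psi')$ is an $M$-equivalence from $Y$ to $Y'$ whose determinants are all congruent to $\pm1$, so $Y\simeq Y'$ by Lemma \ref{detone}. The group above has order $m^{|T(X)|}$, which gives the bound.
\end{proof}

\begin{remark}
Some finiteness assumption on $Z$ is necessary. If $Z$ is the weak product of countably many copies of $S^2$, then $S^2\times Z\simeq Z$. But $S^2\times S\not\simeq S$ for every finite complex $S$, as the total Betti numbers differ. In this example the remainder $\eta_k$ of Section \ref{secremove} is the identity of $S^2$ for every $k$.
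\end{remark}

\begin{thebibliography}{99}

\bibitem{adams} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966), 21--71.

\bibitem{atiyah} M. F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. (3) 11 (1961), 291--310.

\bibitem{berste} I. Berstein, \emph{On the Lusternik-Schnirelmann category of Grassmannians}, Math. Proc. Cambridge Philos. Soc. 79 (1976), 129--134.

\bibitem{boddou} R. Body and R. Douglas, \emph{Rational homotopy and unique factorization}, Pacific J. Math. 75 (1978), 331--338.

\bibitem{charla} L. S. Charlap, \emph{Compact flat Riemannian manifolds. I}, Ann. of Math. (2) 81 (1965), 15--30.

\bibitem{gottli} D. H. Gottlieb, \emph{Evaluation subgroups of homotopy groups}, Amer. J. Math. 91 (1969), 729--756.

\bibitem{himiro} P. Hilton, G. Mislin and J. Roitberg, \emph{Sphere bundles over spheres and non-cancellation phenomena}, J. London Math. Soc. (2) 6 (1972), 15--23.

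\bibitem{hilroi} P. Hilton and J. Roitberg, \emph{On principal $S^3$-bundles over spheres}, Ann. of Math. (2) 90 (1969), 91--107.

\bibitem{hirsh1} R. Hirshon, \emph{The cancellation of an infinite cyclic group in direct products}, Arch. Math. (Basel) 26 (1975), 134--138.

\bibitem{hirsh2} R. Hirshon, \emph{Some cancellation theorems with applications to nilpotent groups}, J. Austral. Math. Soc. Ser. A 23 (1977), 147--165.

\bibitem{huanwu} R. Huang and J. Wu, \emph{Cancellation and homotopy rigidity of classical functors}, arXiv:1706.02917.

\bibitem{mislin} G. Mislin, \emph{Cancellation properties of H-spaces}, Comment. Math. Helv. 49 (1974), 195--200.

\bibitem{serre} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. (2) 58 (1953), 258--294.

\bibitem{varada} K. Varadarajan, \emph{Generalised Gottlieb groups}, J. Indian Math. Soc. 33 (1969), 141--164.

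\bibitem{wilker} C. Wilkerson, \emph{Genus and cancellation}, Topology 14 (1975), 29--36.

\bibitem{zabrod} A. Zabrodsky, \emph{On the genus of finite CW-H-spaces}, Comment. Math. Helv. 49 (1974), 48--64.

\bibitem{ration} \emph{A unique factorization theorem for rational spaces}, preprint (2026), arXiv:2612.34525.

\end{thebibliography}

\end{document}
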